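\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Global stability of boundary layers]
{Global stability of large-amplitude isentropic Navier--Stokes boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Asymptotic and numerical results of Costanzino, Humpherys, Nguyen, and Zumbrun indicate that compressive boundary layers of the isentropic Navier--Stokes equations with $\gamma$-law pressure are spectrally stable. We prove that in the outflow case they are globally stable: for every $\gamma\ge1$, a compressive layer of any amplitude attracts every $H^1$ solution without vacuum, of any size. More generally, we determine the large-time behavior of all such solutions whenever the velocity at the wall is less than that of the oncoming stream. Either the layer forms or a viscous shock detaches from the wall, according to an explicit criterion that does not involve the initial data. The proof rests on an exact Lyapunov function, obtained by minimizing a weighted relative entropy over all monotone pressure profiles, with an entropic penalty on their slope and a potential at the wall. It also gives a stability estimate uniform in the viscosity. By a separate argument we prove global stability of all expansive inflow layers.
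\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the isentropic Navier--Stokes system
\begin{equation}\label{euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=u_{xx},
\end{equation}
on a half-line, with $p=a_0\rho^\gamma$, $a_0>0$, $\gamma\ge1$. The axis is oriented so that the gas crosses the wall $x=0$ from left to right. Writing $v=1/\rho$, we have the \emph{inflow problem}
\begin{equation}\label{inflow}
x>0,\qquad (v,u)(0,t)=(v_0,u_0),\qquad (v,u)(+\infty,t)=(v_+,u_+),
\end{equation}
and the \emph{outflow problem}
\begin{equation}\label{outflow}
x<0,\qquad u(0,t)=u_0,\qquad (v,u)(-\infty,t)=(v_-,u_-),
\end{equation}
with $u_0>0$ in both. Their nonconstant stationary solutions are \emph{boundary layers}. A layer is \emph{compressive} if $v$ decreases in the direction of flow, and \emph{expansive} if $v$ increases. Compressive layers are typically pieces of viscous shock profiles. The states that solutions are expected to approach were classified by Matsumura \cite{M}.

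The basic problem is to decide whether solutions do approach these states. Weak layers are stable under small perturbations \cite{MN,KNZ,GMWZ}, and weak outflow layers also under large ones \cite{HQ}. Expansive inflow layers of any amplitude are stable under small perturbations \cite{MN} and under a restricted class of large ones \cite{FLWZ}. For compressive layers of large amplitude, Costanzino, Humpherys, Nguyen, and Zumbrun \cite{CHNZ} proved spectral stability in several limiting regimes and checked it numerically in between, for $1\le\gamma\le3$. By \cite{NZ}, their spectral condition implies stability under small perturbations. For outflow data that produce a shock in place of a layer, Kang, Oh, and Wang \cite{KOW} proved stability of a weak shock placed far from the wall under small perturbations. They list as open the case of a supersonic far field, where the shock need not be weak.

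These results leave open what happens when both the wave and the perturbation are large. For example, they do not exclude that a large disturbance pulls a strong layer off the wall for good, or leaves it oscillating forever.

We settle this question for all compressive outflow data, that is, whenever $0<u_0<u_-$. Let $\sigma$ be the speed of the shock that slows the stream from $u_-$ to $u_0$. We show that \emph{if $\sigma>0$, every solution converges to the boundary layer, and if $\sigma\le0$, every solution converges to a viscous shock receding from the wall}. There is no restriction on $\gamma\ge1$, on the amplitude, or on the size of the data in $H^1$, and no computation is used. We show also that \emph{every expansive inflow layer attracts every solution}.

\subsection{Discussion and open problems}
Our main tool is a Lyapunov function for the outflow problem. It uses the effective velocity of Kanel' and Bresch--Desjardins \cite{Ka,BD}, with which He and Huang \cite{HH} treated small perturbations of strong shocks on the line. Like the $a$-contraction method of Kang and Vasseur \cite{KV,KVW}, it is built on a weighted relative entropy. That method shifts a weak shock rigidly and closes the estimate with a Poincar\'e inequality. (See also \cite{ZZ} for recent work on large perturbations of shocks on the line.) Here the comparison profile may deform arbitrarily, subject to monotonicity, and the weight is the reciprocal of its pressure. With the right penalty for deformation, the dissipation has a pointwise sign, both in the interior and at the wall.

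Optimization of an entropy over a monotone auxiliary profile goes back to the nonequilibrium free energy of Derrida, Lebowitz, and Speer \cite{DLS}. It provides a Lyapunov function for Burgers' equation on an interval \cite{BDGJL,BP}. Our functional is an analog of theirs for gas dynamics. The inflow result is more classical. It combines the energy inequality of \cite{MN} with pointwise estimates in the manner of \cite{KS,J,Ho}.

We do not treat compressive inflow layers or expansive outflow layers. For the former, the effective velocity carries entropy into the domain through the wall. For the latter, the weight increases along the flow and one dissipation term changes sign. Their global stability at arbitrary amplitude remains open. For the full gas equations no unconditional result is possible, since unstable inflow layers exist \cite{SZ}.

\section{Preliminaries}

Integrals are over the half-line occupied by the gas unless otherwise indicated, and $\|\cdot\|$ is the $L^2$ norm.

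\subsection{Lagrangian formulation}
As in \cite{CHNZ}, we use the mass coordinate $\int_0^x\rho$, which keeps the wall fixed, and we call it $x$ again. With $p=p(v)=a_0v^{-\gamma}$, system \eqref{euler} becomes
\begin{equation}\label{NS}
Dv=u_x,\qquad Du+p_x=\Big(\frac{u_x}{v}\Big)_x,
\end{equation}
where
\[
D=\partial_t+S(t)\partial_x,\qquad S(t)=u_0/v(0,t)>0 .
\]
Since $D\log v=u_x/v$, the effective velocity $h$ satisfies a transport equation:
\begin{equation}\label{heq}
g:=(\log v)_x,\qquad h:=u-g,\qquad Dh=-p_x .
\end{equation}

Initial data are \emph{admissible} if they differ from the far-field state by an $H^1$ function, have $\inf v>0$, and satisfy the boundary conditions. A \emph{strong solution} on $[0,T)$ differs from the far-field state by an element of $C([0,T);H^1)$ and has $v>0$ and $u_{xx}\in L^2_{\rm loc}([0,T);L^2)$.

We use the standard local theory: \emph{admissible data generate a unique strong solution, for a time that depends only on an upper bound for the $H^1$ norm and a positive lower bound for $v$.} See \cite{MN} for inflow and \cite[Proposition 3.1]{KOW} for outflow. The usual iteration uses only smoothness of $p$, so $\gamma=1$ is included, and the solution class is the same in Eulerian coordinates. This is the only result on \eqref{NS} that we quote.

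\subsection{Stationary boundary layers}

\subsubsection{Inflow case}\label{inlayer}
Here $S\equiv s:=u_0/v_0$. An expansive layer exists when
\begin{equation}\label{expcond}
v_0<v_+,\qquad u_+=sv_+,\qquad s^2\le |p'(v_+)| .
\end{equation}
It is given by $\hat u=s\hat v$, $\hat v(0)=v_0$, and
\begin{equation}\label{inprof}
\hat u'/\hat v=p(\hat v)-p(v_+)-s^2(v_+-\hat v).
\end{equation}
By convexity of $p$ we have $0<\hat u'/\hat v\le p(\hat v)$. The difference $\hat v-v_+$ decays exponentially, or like $1/x$ in the sonic case, and so lies in $H^1$.

\subsubsection{Outflow case}\label{outlayer}
Let $0<u_0<u_-$ and $p_-=p(v_-)$. There is a unique $v_m\in(0,v_-)$ with
\[
(p(v_m)-p_-)(v_--v_m)=(u_--u_0)^2 .
\]
The shock from $(v_-,u_-)$ to $(v_m,u_0)$ has mass flux and Eulerian speed
\begin{equation}\label{sigma}
s_m=\frac{u_--u_0}{v_--v_m},\qquad \sigma=u_--s_mv_- .
\end{equation}
Set $s=\max\{s_m,u_-/v_-\}$. Then $s^2\ge s_m^2>|p'(v_-)|$, and $s>s_m$ exactly when $\sigma>0$.

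We parametrize profiles by their pressure $y$. Let $V$ be the inverse function of $p$, let $n=-V'>0$, and put
\begin{equation}\label{UHf}
U(y)=u_-+s(V(y)-v_-),\qquad H(y)=u_--\frac{y-p_-}{s},\qquad f=H-U .
\end{equation}
The function $f$ is strictly concave, with $f(p_-)=0$, $f'(p_-)>0$, and $f(+\infty)=-\infty$. So it has a second simple zero $p_+>p_-$ and is positive in between. The viscous shock with left state $(v_-,u_-)$ and mass flux $s$ is
\begin{equation}\label{prof}
(\hat v,\hat u)=(V(\hat y),U(\hat y)),\qquad \hat y'=\gamma\hat yf(\hat y),\qquad \hat y(\pm\infty)=p_\pm .
\end{equation}
Its effective velocity is $H(\hat y)$.

To describe the wall, put
\[
v_0=v_--\frac{u_--u_0}{s},\qquad p_0=p(v_0),\qquad p_*=p_-+s(u_--u_0),
\]
and
\begin{equation}\label{f0}
f_0(y)=H(y)-u_0=\frac{p_*-y}{s}.
\end{equation}
Then $U(p_0)=u_0$, so $f-f_0=u_0-U$ has the sign of $y-p_0$. Also $v_m\le v_0<v_-$, which gives
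\[
\frac{p_0-p_-}{s}\le\frac{p(v_m)-p_-}{s_m}=u_--u_0,
\]
with equality only if $s=s_m$. Thus $f(p_0)\ge0$, with equality exactly when $\sigma\le0$. Since $u_0-sv_0=u_--sv_-$, there are two cases:
\begin{equation}\label{cases}
\begin{aligned}
\sigma>0:&\qquad p_-<p_0<p_*<p_+,&\quad u_0&=sv_0;\\
\sigma\le0:&\qquad p_-<p_0=p_*=p_+,&\quad u_0&=sv_0+\sigma .
\end{aligned}
\end{equation}

If $\sigma>0$ we normalize $\hat y(0)=p_0$. The restriction of \eqref{prof} to $x\le0$ is then a stationary solution with $S=s$. Every compressive outflow layer arises in this way. Indeed, such a layer has mass flux $u_-/v_-$ and solves the corresponding equation \eqref{prof} with $f(p_0)>0$, and the comparison above then forces $u_-/v_->s_m$.

\subsection{Preliminary estimates}
Let $Q'=-p$, and for a function $G$ write $G(v|w)=G(v)-G(w)-G'(w)(v-w)$.

\begin{lemma}
For $v,w,y>0$,
\begin{align}
Q(v|w)&\ge p(w)\big(v-w-w\log(v/w)\big),\label{Q1}\\
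Q(v)-Q(V(y))&\ge y^2n(y)\log(p(v)/y),\label{Q2}\\
p(v|w)&\ge p(w)(v-w)^2/(vw).\label{Q3}
\end{align}
For $w$ in a compact subset of $(0,\infty)$ and all $v>0$,
\begin{equation}\label{Q4}
\begin{aligned}
v+vp(v)&\le C(1+Q(v|w)),\\
|\log(v/w)|&\le C\big(Q(v|w)^{1/2}+Q(v|w)\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
Q(v|w)=p(w)\int_w^v\big(1-(w/z)^\gamma\big)dz,\qquad
Q(v)-Q(V(y))=y^2n(y)\int_1^{p(v)/y}\!z^{-1/\gamma}dz .
\]
Both integrals are nondecreasing in $\gamma$ for fixed endpoints. Comparison with $\gamma=1$ gives \eqref{Q1} and \eqref{Q2}. With $z=w/v$,
\[
p(v|w)/p(w)=z^\gamma-1+\gamma(z^{-1}-1)\ge\gamma(z+z^{-1}-2),
\]
which gives \eqref{Q3}. Finally, \eqref{Q4} follows from \eqref{Q1} and the fact that $vp(v)-(\gamma-1)Q(v)$ is constant.
\end{proof}

\subsection{Lyapunov function formulation}
We return to the outflow problem. Let $\cY$ be the set of nondecreasing, locally absolutely continuous functions $y:(-\infty,0]\to[p_-,p_*]$ with $y(-\infty)=p_-$. For $y\in\cY$ and a state $(v,h)$, write
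\[
k=h-H(y),\qquad r=\frac{p(v)}{y},\qquad F=\frac{y'}{\gamma y},\qquad N=f(y)-F .
\]
Thus $N$ is the defect in the profile equation \eqref{prof}. Define
\begin{align*}
\Lambda(v,h,y)&=\frac1y\Big(\frac{k^2}{2}+Q(v|V(y))\Big),\\
\Phi(F,f)&=F\log\frac Ff-F+f=\sup_{\tau\in\mathbb R}\big(\tau F-(e^\tau-1)f\big),\\
\Pi(y)&=\int_{p_0}^y\log\frac{f(z)}{f_0(z)}\,\frac{dz}{\gamma z}.
\end{align*}
The supremum defines $\Phi$ when $F$ or $f$ vanishes, and shows that $\Phi$ is convex and lower semicontinuous. All three functions are nonnegative, and $\Pi$ is continuous on $[p_-,p_*]$. Set
\begin{equation}\label{E}
\begin{gathered}
\cE(v,h;y)=\int\Lambda(v,h,y)\,dx+\frac1s\int\Phi(F,f(y))\,dx+\frac1s\,\Pi(y(0)),\\
E(v,h)=\inf_{y\in\cY}\cE(v,h;y).
\end{gathered}
\end{equation}

We shall need
\begin{equation}\label{e}
e:=-\partial_y\Lambda=\frac{k^2}{2y^2}-\frac{k}{sy}+\frac{Q(v)-Q(V(y))}{y^2},
\end{equation}
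and the bounds
\begin{equation}\label{basic}
|e|\le C(1+\Lambda),\qquad \int F\le C,\qquad \int f(y)\le C(1+\cE),
\end{equation}
in which $C$ is independent of $v,h,y$. The first follows from \eqref{Q4}, the second from monotonicity, and the third by taking $\tau=-1$ in $\Phi$. In particular, $y-p_-\in L^1$ whenever $\cE<\infty$.

\section{Main results}

\subsection{Outflow case}
Let $\gamma\ge1$, $v_->0$, and $0<u_0<u_-$ be arbitrary, with $\sigma$ and $(\hat v,\hat u)$ as in Section \ref{outlayer}.

\begin{theorem}[Lyapunov function]\label{lyap}
The quantity $E(t):=E(v(t),h(t))$ is nonincreasing along every strong solution of the outflow problem.
\end{theorem}

\begin{theorem}[Global stability of compressive layers]\label{layer}
Let $\sigma>0$. For all admissible data the strong solution is global, $v$ is bounded above and away from zero uniformly in time, and
\[
\|(v,u)(t)-(\hat v,\hat u)\|_{L^2\cap L^\infty}\to0\qquad\text{as }t\to\infty .
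\]
\end{theorem}

\begin{theorem}[Detachment]\label{shock}
Let $\sigma\le0$. For all admissible data the strong solution is global, and $v$ is bounded above and away from zero uniformly in time. There is a smooth function $X$ such that, as $t\to\infty$,
\[
X(t)\to-\infty,\qquad X'(t)\to\sigma/v_0,
\]
and
\[
\sup_{x\le0}\big|(v,u)(x,t)-(\hat v,\hat u)(x-X(t))\big|\to0 .
\]
\end{theorem}

Theorem \ref{lyap} also controls the small-viscosity limit. Replace the viscous term in \eqref{NS} by $\eps(u_x/v)_x$, and put
\[
\mathcal H_\eps(t)=\int\Big(\frac12\Big(u-\eps\frac{v_x}{v}-u_-\Big)^2+Q(v|v_-)\Big)dx .
\]

\begin{corollary}\label{inviscid}
If $\sigma>0$, every strong solution satisfies
\[
\sup_{t\ge0}\mathcal H_\eps(t)\le C\big(\mathcal H_\eps(0)+\eps\big),
\]
with $C$ independent of $\eps>0$ and of the data. If $\sigma\le0$, then $\mathcal H_\eps(t)\to\infty$ for every strong solution.
\end{corollary}

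\subsection{Inflow case}
The following result is proved in Appendix \ref{app}.

\begin{theorem}[Global stability of expansive layers]\label{inthm}
Let $\gamma\ge1$, assume \eqref{expcond}, and let $(\hat v,\hat u)$ be the layer of Section \ref{inlayer}. For all admissible data the strong solution of the inflow problem is global, $v$ is bounded above and away from zero uniformly in time, and $\|(v,u)(t)-(\hat v,\hat u)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{theorem}

\section{Variational analysis}

\subsection{The optimal profile}

\begin{lemma}\label{min}
Let $v-v_-\in H^1$, $\inf v>0$, and $h-u_-\in L^2$. Then the infimum in \eqref{E} is attained at some $y\in C^1((-\infty,0])$ for which $N$ is absolutely continuous and
\begin{equation}\label{EL}
N'=s\,e\,y',\qquad N(-\infty)=0,\qquad N(0)=u_0-U(y(0)).
\end{equation}
Moreover, $0\le y'\le\exp(C(1+E))$.
\end{lemma}

\begin{proof}
\emph{Step 1: existence.} The constant $y\equiv p_-$ gives $\cE<\infty$. Let $y_j$ be any minimizing sequence. Since $|y-p_-|\le s|k|+s|h-u_-|$, the functions $y_j-p_-$ are bounded in $L^2$. For a measurable set $A$ and $\tau>0$, the dual formula for $\Phi$ gives
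\[
\tau\int_AF_j\le C+\exp(\tau)\,|A|\max f .
\]
So the $F_j$ are equi-integrable. Along a subsequence, $y_j\to y$ uniformly and $F_j\rightharpoonup F$ weakly in $L^1$ on each interval $[-L,0]$. The limit is monotone and $y-p_-\in L^2$, so $y\in\cY$. It is a minimizer by Fatou's lemma, convexity of $\Phi$, and continuity of $\Pi$.

\emph{Step 2: the interior equation.} In Steps 2 and 3 we assume that $h$ is bounded, so that $e$ is bounded. Let $\varphi\in C_c^\infty(-\infty,0)$, and define $y_\delta\in\cY$ for small $|\delta|$ by $y_\delta(x+\delta\varphi(x))=y(x)$. Then $(y_\delta-y)/\delta\to-\varphi y'$ in $L^1$. Hence $\int\Lambda$ changes by $\delta\int e\varphi y'+o(\delta)$. By a change of variables, $\int\Phi$ changes by
\[
\int\big(\delta\varphi'f(y)-F\log(1+\delta\varphi')\big)=\delta\int N\varphi'+o(\delta).
\]
Therefore $N'=sey'$ in distributions. It follows that $F$ is absolutely continuous up to $x=0$ and solves a linear equation, whose solution is
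\begin{equation}\label{Fformula}
F(x)=F(0)\exp\Big(-\int_x^0\gamma y\big(f'(y)-se\big)\Big).
\end{equation}
By \eqref{basic}, this implies
\begin{equation}\label{harnack}
F(x)\le\exp(C(1+E))\int_{x-1}^xF .
\end{equation}
This gives the bound on $y'$, and also $F(-\infty)=N(-\infty)=0$.

\emph{Step 3: the boundary condition.} First, $y\not\equiv p_-$. To see this, replace the constant $p_-$ by the translate of $\hat y$ with value $p_-+\delta$ at $x=0$. Then $\int\Phi$ stays zero and $\int\Lambda$ changes by $O(\delta)$, while $\Pi$ decreases by at least $c\delta\log(1/\delta)$. So the constant is not a minimizer, and $F>0$ on $(-\infty,0]$ by \eqref{Fformula}.

Next replace $y$ by $y(\cdot-\delta)$, $\delta>0$. Then $\int\Lambda$ changes by
\[
\delta\int ey'+o(\delta)=\delta N(0)/s+o(\delta).
\]
The other two terms in $\cE$ change by
\[
-\frac1s\int_{-\delta}^0\big(\Phi+\Pi'(y)y'\big)=-\frac1s\int_{-\delta}^0\Big(F\log\frac{F}{f_0(y)}+N\Big).
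\]
Minimality therefore gives
\begin{equation}\label{bvar}
\int_{-\delta}^0F\log\frac F{f_0(y)}\le o(|\delta|).
\end{equation}
Since $F(0)>0$ and $f_0(p_*)=0$, this excludes $y(0)=p_*$. We may thus extend $y$ linearly, as a $C^1$ function, a little beyond $x=0$, and obtain \eqref{bvar} for $\delta<0$ as well. Hence
\begin{equation}\label{F0}
F(0)=f_0(y(0)),
\end{equation}
which is the last condition in \eqref{EL}.

\emph{Step 4: unbounded $h$.} Let $h_j$ be the truncation of $h$ at $\pm j$, and let $y_j$ be a minimizer for $(v,h_j)$. With $\omega_j=\|h_j-h\|\to0$, we have for every $y$ with $\cE(v,h;y)<\infty$
\[
|\cE(v,h_j;y)-\cE(v,h;y)|\le C\omega_j\big(\omega_j+\cE(v,h;y)^{1/2}\big),
\]
and the same with $h$ and $h_j$ exchanged. So $y_j$ is a minimizing sequence for $(v,h)$. By Step 1, a subsequence converges locally uniformly to a minimizer $y$. The corresponding $e_j$ converge to $e$ in $L^1(-L,0)$ for each $L$. Hence \eqref{Fformula} and \eqref{F0} pass to the limit, and they imply \eqref{harnack} and \eqref{EL}.
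\end{proof}

\subsection{Dissipation}
Let $(v,u)$ be a strong solution. At each time fix a minimizer $y$ given by Lemma \ref{min}, and set
\begin{equation}\label{diss}
\cD=\int\frac{r_x^2}{\gamma r}+s\int\Big(\frac{rk^2}{2y^2}+n(y)(r\log r-r+1)\Big)y'\ \ge0 .
\end{equation}
We make no claim about the dependence of $y$ on $t$.

\begin{proposition}\label{dini}
The function $E(t)$ is continuous, and its upper right Dini derivative satisfies $d^+E/dt\le-\cD$ at every time.
\end{proposition}

\begin{proof}
Locally in time, $v$ stays in a compact subset of $(0,\infty)$, and $(v,h)$ is continuous in $L^2$. Continuity of $E$ follows from an estimate like that in Step 4 above.

Fix a time $t_0$ and freeze its minimizer $y$. Since $E(t)\le\cE(v(t),h(t);y)$ with equality at $t_0$, it suffices to differentiate $\int\Lambda$ with $y$ fixed. We have $\Lambda_v=1-r$ and $\Lambda_h=k/y$, so
\[
D\Lambda=(1-r)u_x-\frac{kp_x}{y}-S\,e\,y' .
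\]
The right side is continuous in $t$ with values in $L^1$. Integrate along the lines $\dot x=S(t)$. Because $S>0$, these lines only leave the domain at $x=0$. We discard the outgoing flux of $k^2/2y$, so no trace of $h$ is needed. Using $s\int ey'=N(0)$, we get at $t_0$
\begin{equation}\label{d1}
\frac{d^+E}{dt}\le-S\,\frac{Q(v|V(y))}{y}\Big|_{x=0}-\frac SsN(0)+\int\Big((1-r)u_x-\frac{kp_x}{y}\Big).
\end{equation}

\emph{Interior terms.} From $p=ry$ and $g=-p_x/(\gamma p)$,
\[
\frac{p_x}{y}=r_x+\frac{ry'}{y},\qquad u-U(y)=k+N-\frac{r_x}{\gamma r}.
\]
Both $r-1$ and $u-U(y)$ lie in $H^1$. By \eqref{EL}, the latter equals $N(0)$ at $x=0$. Since $U'=-sn$, integration by parts gives
\[
\int(1-r)u_x=(1-r(0))N(0)+\int r_x\Big(k+N-\frac{r_x}{\gamma r}\Big)+s\int(r-1)n\,y' .
\]
By \eqref{EL} again,
\[
\int r_xN=(r(0)-1)N(0)-s\int r\,e\,y'+N(0).
\]
The terms $r_xk$ cancel, as do the terms containing $r(0)$. The integral in \eqref{d1} thus equals
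\[
N(0)-\int\frac{r_x^2}{\gamma r}-s\int\Big(re+\frac{rk}{sy}-(r-1)n\Big)y' .
\]
By \eqref{e} and \eqref{Q2},
\[
re+\frac{rk}{sy}=\frac{rk^2}{2y^2}+r\,\frac{Q(v)-Q(V(y))}{y^2}\ge\frac{rk^2}{2y^2}+n\,r\log r .
\]
Hence $d^+E/dt\le-\cD+B$, where
\[
B=\Big(1-\frac Ss\Big)N(0)-S\,\frac{Q(v|V(y))}{y}\Big|_{x=0}.
\]

\emph{Boundary term.} Write $v=v(0,t_0)$, $w=V(y(0))$, and $b=u_0/s$. Then $S=sb/v$ and $N(0)=s(v_0-w)$. By \eqref{Q1},
\[
\frac{vB}{s}\le(v-b)(v_0-w)-bG,\qquad G:=v-w-w\log\frac vw\ge0 .
\]
By \eqref{cases}, either $v_0=b$ or $b\le v_0\le w$. In both cases $v_0-w=\theta(b-w)$ for some $\theta\in[0,1]$. Therefore
\begin{align*}
\frac{vB}{s}&\le\theta\big((v-b)(b-w)-bG\big)\\
&=-\theta\,bw\Big[\Big(\frac vb-1-\log\frac vb\Big)+\Big(\frac bw-1-\log\frac bw\Big)\Big]\le0 .\qedhere
\end{align*}
\end{proof}

A continuous function whose upper right Dini derivative is everywhere nonpositive is nonincreasing. Consequently, if $\phi$ is continuous and $\phi\le\cD$, then
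\begin{equation}\label{intdiss}
E(t_2)+\int_{t_1}^{t_2}\phi(t)\,dt\le E(t_1)\qquad(t_1\le t_2).
\end{equation}
The choice $\phi=0$ proves Theorem \ref{lyap}.

\section{Proof of the main theorems}

Let $(v,u)$ be the maximal strong solution of the outflow problem, and let $y$ be the minimizer chosen at time $t$. In Sections \ref{bounds}--\ref{far}, constants may depend on the data but not on time. Time integrals are restricted to the interval of existence.

\subsection{Uniform bounds}\label{bounds}

\begin{proposition}\label{unif}
The solution is global, and
\begin{equation}\label{unifbd}
C^{-1}\le v\le C,\qquad \|v_x\|+\|u_x\|+\|z\|\le C,\qquad\int_t^{t+1}\|u_{xx}\|^2\le C,
\end{equation}
where $z:=u-u_--s(v-v_-)$. Moreover, $(v,u)$ is bounded and uniformly continuous on $(-\infty,0]\times[0,\infty)$.
\end{proposition}

\begin{proof}
\emph{Step 1: consequences of $E\le E(0)$.} Put $\ell=\log(v/V(y))$, so that $g=\ell_x-F$. Let $I$ run over the intervals $[-j-1,-j]$, $j=0,1,\dots$. By \eqref{Q4}, \eqref{basic}, and Lemma \ref{min},
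\begin{equation}\label{s1}
\begin{gathered}
\|k\|+\|y'\|_{L^1\cap L^\infty}+\|f(y)\|_{L^1}\le C,\\
\int_I(v+|\log v|)\le C,\qquad \sum_I\Big(\int_I|\ell|\Big)^2\le C .
\end{gathered}
\end{equation}
In particular, each $I$ contains a point where $|\log v|\le C$. Let $P(t)=\int p_x^2/p$, a continuous function of $t$. Integrating the derivatives of $\log v$, $\sqrt p$, and $\sqrt r$ from these points, we find
\begin{equation}\label{s2}
\|\log v\|_\infty\le C(1+\|g\|),\qquad \|p\|_\infty\le C(1+P),\qquad \|r\|_\infty\le C(1+\cD).
\end{equation}
Since $\gamma\ge1$, also $S\le C(1+P)$. Furthermore,
\[
P\le2\int\Big(\frac{yr_x^2}{r}+\frac{ry'^2}{y}\Big)\le C(1+\cD).
\]
So \eqref{intdiss} gives
\begin{equation}\label{Pint}
\int_t^{t+1}P\le C .
\end{equation}

\emph{Step 2: a coercivity estimate.} We claim that
\begin{equation}\label{coerc}
\|g\|^2\le C\Big(1+\int\frac{u_x^2}{v}\Big).
\end{equation}
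Let $\psi=u-H(y)=k+g$. Let $\chi_I\in C_c^\infty(I)$ be translates of one function of integral one. Then
\[
\int\chi_I\psi=\int\big(\chi_Ik-\chi_I'\ell-\chi_IF\big),
\]
and, because $\int_Iv\le C$,
\[
\sup_I\Big|\psi-\int\chi_I\psi\Big|\le C\Big(\int_I\frac{u_x^2}{v}\Big)^{1/2}+C\int_Iy' .
\]
Squaring, summing over $I$, and using \eqref{s1} proves \eqref{coerc}.

\emph{Step 3: the bound on $g$.} Fix smooth functions $w$ and $\zeta$ on $(-\infty,0]$ as follows: $w=u_-$ for $x\le-2$ and $w=u_0$ for $x\ge-1$, while $\zeta=1$ for $x\le-1$ and $\zeta=0$ near $x=0$. Put
\[
J=\int\Big(\frac{(u-w)^2}{2}-\zeta\,\frac{(h-w)^2}{2}-w'\log v\Big).
\]
Substitute $u=h+g$ and $h=k+H(y)$, and integrate $(H(y)-w)g$ by parts. This yields
\begin{align*}
J={}&\frac{\|g\|^2}{2}+\int kg+\frac1s\int y'\log v\\
&+(H(y)-u_0)\log v\,\Big|_{x=0}+\int(1-\zeta)\frac{(h-w)^2}{2}.
\end{align*}
By \eqref{s1} and \eqref{s2},
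\begin{equation}\label{Jg}
\big|J-\tfrac12\|g\|^2\big|\le C(1+\|g\|).
\end{equation}

Since $u-w$ and $\zeta$ vanish at $x=0$, equations \eqref{NS} and \eqref{heq} give
\begin{align*}
\frac d{dt}\int\frac{(u-w)^2}{2}&=-\int(u-w)(p_x+Sw')-\int(u_x-w')\frac{u_x}{v},\\
\frac d{dt}\int\zeta\frac{(h-w)^2}{2}&=-\int\zeta(h-w)(p_x+Sw')+S\int\zeta'\frac{(h-w)^2}{2},\\
\frac d{dt}\int w'\log v&=\int w'\Big(\frac{u_x}{v}-Sg\Big).
\end{align*}
In $J'$ the terms containing $w'$ cancel, because $\zeta=1$ on the support of $w'$. Using $-\int gp_x=P/\gamma$, we obtain
\[
J'=-\int\frac{u_x^2}{v}+\frac P\gamma-\int(1-\zeta)(h-w)p_x-S\int\zeta'\frac{(h-w)^2}{2}.
\]
Now $h$ is bounded in $L^2(-1,0)$, and $\|p_x\|\le(P\|p\|_\infty)^{1/2}\le C(1+P)$. With \eqref{coerc} and \eqref{Jg} this gives
\[
J'+cJ\le C(1+P).
\]
By \eqref{Pint}, $J$ is bounded above. Hence $\|g\|\le C$, and \eqref{s2} gives the bounds on $v$ and $v_x$. In particular, $S$ and $\|\psi\|$ are bounded. So is $\|z\|$, because
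\[
z=k+g+f(y)-s(v-V(y)).
\]

\emph{Step 4: the bound on $u_x$.} Since $\psi(0)=u_0-H(y(0))$ is bounded,
\[
\|u_x\|^2=u_x\psi\big|_{x=0}-\int u_{xx}\psi-\frac1s\int u_xy'\le C\big(\|u_x\|_\infty+\|u_{xx}\|\big).
\]
Together with $\|u_x\|_\infty^2\le2\|u_x\|\,\|u_{xx}\|$, this gives
\[
\|u_x\|^2\le C(1+\|u_{xx}\|),\qquad\|u_x\|_\infty^2\le C(1+\|u_{xx}\|^{3/2}).
\]
Multiplying the momentum equation by $-u_{xx}$, we therefore obtain
\[
\frac d{dt}\|u_x\|^2+2c\|u_{xx}\|^2\le C\big(1+\|u_x\|^2+\|u_x\|_\infty^2\big)\le c\|u_{xx}\|^2+C .
\]
Since $\|u_x\|^2\le C(1+\|u_{xx}\|^2)$, the remaining bounds in \eqref{unifbd} follow.

By \eqref{NS}, $\int_t^{t+1}\|(v_t,u_t)\|^2\le C$. So the $H^1$ norm of $(v-v_-,u-u_-)$ stays bounded on bounded time intervals, and the solution is global. The function $u$ is bounded because $z$ is bounded in $H^1$. Uniform continuity follows by interpolating between the bounds on $(v_t,u_t)$ and $(v_x,u_x)$.
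\end{proof}

\subsection{Convergence of the specific volume}
Put
\[
d(t)=|v(0,t)-v_0|+\inf_{X\in\mathbb R}\ \sup_{x\le0}|v(x,t)-\hat v(x-X)| .
\]

\begin{lemma}\label{vconv}
We have $d(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We first show that for each $\alpha>0$ there is $\delta>0$ such that $\cD<\delta$ implies $d<\alpha$.

By Proposition \ref{unif}, $r$ lies in a fixed compact subset of $(0,\infty)$, and $\|r-1\|\le C$. Hence
\[
\cD\ge c\|r_x\|^2+c\int\big(k^2+(r-1)^2\big)y',\qquad|e|\le C\big(k^2+|k|+|r-1|\big).
\]
By interpolation and \eqref{EL},
\begin{equation}\label{small}
\|r-1\|_\infty^2\le C\cD^{1/2},\qquad s|V(y(0))-v_0|\le\|N\|_\infty\le C(\cD^{1/2}+\cD).
\end{equation}
So for small $\cD$, the function $v$ is uniformly close to $V(y)$, and $y(0)$ is close to $p_0$. In particular, $y(x_1)=(p_-+p_0)/2$ for some $x_1<0$. Choose $X$ with $\hat y(x_1-X)=y(x_1)$.

Since $y'=\gamma y(f(y)-N)$, Gronwall's inequality gives
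\[
|y(x)-\hat y(x-X)|\le C_L\|N\|_\infty\qquad\text{for }|x-x_1|\le L,\ x\le0 .
\]
For $x<x_1-L$, each of the two functions lies between $p_-$ and its value at $x_1-L$. For $x_1+L<x\le0$, each lies between its value at $x_1+L$ and $p_+$. Thus
\[
\sup_{x\le0}|y(x)-\hat y(x-X)|\le C_L\|N\|_\infty+C\exp(-cL).
\]
Choosing $L$ large and then $\delta$ small proves the assertion.

We may now apply \eqref{intdiss} with $\phi=\delta\min\{1,(d-\alpha)_+\}$. This function is therefore integrable on $(0,\infty)$. It is also uniformly continuous, so it tends to zero. As $\alpha$ is arbitrary, $d\to0$.
\end{proof}

Choose $X(t)$ such that
\begin{equation}\label{Xt}
\sup_{x\le0}|v(x,t)-\hat v(x-X(t))|\to0 .
\end{equation}
Then $\hat v(-X(t))\to v_0$. If $\sigma>0$, this forces $X(t)\to0$, and we take $X\equiv0$. If $\sigma\le0$, it forces $X(t)\to-\infty$. In both cases \eqref{cases} gives
\[
S(t)-s\to c_*:=\min\{\sigma,0\}/v_0 .
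\]

\subsection{Convergence of the velocity}
Conservation of mass reads $v_t+(S-s)v_x=z_x$. Let $t_j\to\infty$ and $x_j\le0$. By Proposition \ref{unif}, a subsequence of $(v,z)(x_j+x,t_j+t)$ converges locally uniformly on $(-\infty,0]\times\mathbb R$, and on $\mathbb R^2$ if $x_j\to-\infty$. The limit satisfies
\begin{equation}\label{limit}
v^\infty_t+c_*v^\infty_x=z^\infty_x\quad\text{in distributions},\qquad\sup_t\|z^\infty(t)\|\le C .
\end{equation}

Suppose that $\sigma\le0$, and take $x_j=X(t_j)$. By \eqref{Xt} and uniform continuity of $v$, there is $\tau_0>0$ such that $|X(t)-X(t')|\le C$ whenever $t$ is large and $|t-t'|\le\tau_0$. Hence $X(t_j+t)-X(t_j)$ is bounded for $t$ in bounded sets. Since $\hat v$ is strictly monotone, it converges locally uniformly along the subsequence to a continuous function $\xi(t)$, with
\[
\xi(0)=0,\qquad v^\infty(x,t)=\hat v(x-\xi(t)).
\]
Test \eqref{limit} with $\varphi(t)\chi(x/R)$, where $\varphi,\chi\in C_c^\infty(\mathbb R)$ and $\chi(0)=1$, and let $R\to\infty$. The contribution of $z^\infty$ is $O(R^{-1/2})$. Since $\int_{\mathbb R}(\hat v(x-\xi)-\hat v(x))\,dx=(v_--v_0)\xi$, we find
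\[
\int_{\mathbb R}(\varphi'\xi+c_*\varphi)\,dt=0 .
\]
Thus $\xi(t)=c_*t$. The sequence $t_j$ was arbitrary, so
\begin{equation}\label{speed}
X(t+\tau)-X(t)\to c_*\tau\qquad\text{as }t\to\infty,\text{ locally uniformly in }\tau .
\end{equation}
This holds trivially when $\sigma>0$.

Now let $x_j\le0$ be arbitrary, with $\sigma$ of either sign. By \eqref{Xt} and \eqref{speed}, $v^\infty$ is a constant or a translate of $\hat v(x-c_*t)$. Then \eqref{limit} gives $z^\infty_x=0$, and square integrability gives $z^\infty=0$. Therefore $\|z(t)\|_\infty\to0$, and
\[
u-\hat u(\cdot-X)=z+s\big(v-\hat v(\cdot-X)\big)\to0\quad\text{uniformly}.
\]

\begin{proof}[Proof of Theorem \ref{shock}]
It remains only to smooth $X$. Take $\beta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\beta(t-j)=1$, and put
\[
\tilde X(t)=\sum_{j\ge0}\beta(t-j)\big(X(j)+c_*(t-j)\big).
\]
By \eqref{speed}, $\tilde X-X\to0$ and $\tilde X'\to c_*=\sigma/v_0$.
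\end{proof}

\subsection{The far field}\label{far}

\begin{proof}[Proof of Theorem \ref{layer}]
Only convergence in $L^2$ remains. The energy density $\eta=\frac12(u-u_-)^2+Q(v|v_-)$ satisfies
\[
\eta_t+\Big(S\eta+(u-u_-)\Big(p-p_--\frac{u_x}{v}\Big)\Big)_x=-\frac{u_x^2}{v}.
\]
We have $S\to s$ and $s^2>|p'(v_-)|$. By uniform convergence, there are therefore $L,t_0,c_0>0$ such that
\[
S\eta+(u-u_-)(p-p_-)\ge2c_0\eta\qquad\text{for }x\le-L,\ t\ge t_0 .
\]
For $K>L$ and $T>t_0$, use the weight
\[
\chi(x,t)=\Big(1+\exp\big(\delta(x+K+c_0(T-t))\big)\Big)^{-1}.
\]
It satisfies $\chi_t=-c_0\chi_x$ and $0<-\chi_x\le\delta\chi$. In $\frac d{dt}\int_{-\infty}^{-L}\chi\eta$, the interior integrand is at most
\[
-c_0|\chi_x|\eta+|\chi_x|\,\frac{|u-u_-|\,|u_x|}{v}-\chi\frac{u_x^2}{v}.
\]
This is nonpositive for a small fixed $\delta>0$. The flux at $x=-L$ is at most $C\chi(-L,t)(1+\|u_x\|_\infty)$, and by \eqref{unifbd} its integral over $[t_0,T]$ is at most $C\exp(-\delta K)$. Hence
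\[
\frac12\int_{-\infty}^{-K}\eta(x,T)\,dx\le\int(\chi\eta)(x,t_0)\,dx+C\exp(-\delta K).
\]
The integral on the right tends to zero as $T\to\infty$, by dominated convergence. Combining this with uniform convergence on $[-K,0]$ and letting $K\to\infty$ completes the proof.
\end{proof}

\subsection{Uniformity in the viscosity}

\begin{proof}[Proof of Corollary \ref{inviscid}]
The scaling $(x,t)\to(x/\eps,t/\eps)$ reduces the claim to $\eps=1$, where $\mathcal H_1=p_-\int\Lambda(v,h,p_-)$.

Let $\sigma>0$. Then $p_*<p_+$, so $y-p_-\le Cf(y)$ on $[p_-,p_*]$. Integrating the inequality $|\partial_y\Lambda|\le C(1+\Lambda)$ gives
\[
\Lambda(v,h,p_-)\le C\Lambda(v,h,y)+C(y-p_-).
\]
By \eqref{basic} and Theorem \ref{lyap}, $\mathcal H_1(t)\le C(1+E(t))\le C(1+E(0))$. The choice $y\equiv p_-$ shows that $E(0)\le C(1+\mathcal H_1(0))$. None of these constants depends on the data.

If $\sigma\le0$, Theorem \ref{shock} shows that $v$ is close to $v_0\ne v_-$ on an interval whose length tends to infinity.
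\end{proof}

\appendix
\section{Global stability: expansive inflow case}\label{app}

We prove Theorem \ref{inthm}. Here $x>0$, $D=\partial_t+s\partial_x$, and $(\hat v,\hat u)$ is the layer \eqref{inprof}. Write $\psi=u-\hat u$, $p_+=p(v_+)$, and $q=p-u_x/v$. Then
\begin{equation}\label{qeq}
Du=-q_x,\qquad D\log v=p-q .
\end{equation}
Constants may depend on the data but not on time.

\subsection{Energy estimate}
This step is due to \cite{MN}. The perturbation vanishes at $x=0$, so
\[
\frac d{dt}\int\Big(\frac{\psi^2}{2}+Q(v|\hat v)\Big)+\int\Big(\frac{\psi_x^2}{v}+\hat u'p(v|\hat v)\Big)=\int\frac{\hat u'(v-\hat v)\psi_x}{v\hat v}.
\]
By Young's inequality, the bound $0<\hat u'/\hat v\le p(\hat v)$, and \eqref{Q3}, the right side is at most half of the second integral on the left. Hence
\begin{equation}\label{inenergy}
\int\big(\psi^2+Q(v|\hat v)\big)+\int_0^t\!\!\int\Big(\frac{\psi_x^2}{v}+\hat u'p(v|\hat v)\Big)\le C .
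\end{equation}

\subsection{Pointwise bounds}
Fix a particle path $x=x_0+st$. It starts on the initial line or at the wall, so $|\log v|\le C$ at its starting point. Put $\xi=x-x_0-st$, and let $\langle\cdot\rangle$ denote integration over $0\le\xi\le1$. By \eqref{inenergy} and \eqref{Q4},
\[
\langle u^2+v+|\log v|+vp\rangle\le C .
\]
From \eqref{qeq},
\[
\frac d{dt}\Big(\log v\big|_{\xi=0}+\big\langle(1-\xi)u-\log v\big\rangle\Big)=p\big|_{\xi=0}-\langle p\rangle .
\]
By Jensen's inequality, $\langle p\rangle\ge p(\langle v\rangle)\ge c$. The quantity being differentiated is $\log v+O(1)$, and it decreases whenever $v$ is large. Therefore $v\le C$.

Next fix $0\le\chi\in C_c^\infty(0,1)$ with $\langle\chi\rangle=1$, and put
\[
\theta(\xi,t)=\langle\chi v\rangle^{-1}\int_\xi^1\chi v .
\]
Here $\langle\chi v\rangle\ge\exp\langle\chi\log v\rangle\ge c$. Since $D\int_\xi^1\chi v=-\chi u-\int_\xi^1\chi'u$, we have $|D\theta|\le C(1+|u|)$. Using $vq=vp-u_x$, we obtain
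\[
\frac d{dt}\Big(\log v\big|_{\xi=0}+\langle\theta u\rangle\Big)
=p\big|_{\xi=0}-\frac{\langle\chi vp+\chi'u\rangle}{\langle\chi v\rangle}+\langle uD\theta\rangle\ge p\big|_{\xi=0}-C .
\]
This quantity is again $\log v+O(1)$, and it increases whenever $v$ is small. Therefore $v\ge C^{-1}$.

\subsection{Derivative bounds}
Put $K=\int\big(u_x^2/(2v)-(p-p_+)u_x\big)$. For a large constant $C_0$, the quantity $K+C_0$ is comparable to $1+\|u_x\|^2$. Multiply the momentum equation by $u_t$, which vanishes at the wall, and use $v_t=u_x-sv_x$ together with
\[
u_xp_x+\frac{u_x^2v_x}{2v^2}=u_xq_x+\Big(\frac{u_x^2}{2v}\Big)_x .
\]
The result, valid for strong solutions by the usual regularization in time, is
\[
K'+\|Du\|^2+\frac{s\,u_x(0,t)^2}{2v_0}=-\int\Big(\frac{u_x^3}{2v^2}+p'(v)u_x^2\Big).
\]
Moreover,
\[
\|u_x\|_\infty\le C\big(1+\|q-p_+\|_{H^1}\big)\le C\big(1+\|u_x\|+\|Du\|\big).
\]
So the right side of the identity is at most
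\[
\tfrac12\|Du\|^2+C(1+\|u_x\|^2)(K+C_0).
\]
By \eqref{inenergy}, $\int_t^{t+1}\|u_x\|^2\le C$. The uniform Gronwall lemma then gives
\[
\|u_x\|\le C,\qquad\int_t^{t+1}\big(\|Du\|^2+u_x(0,\cdot)^2\big)\le C .
\]

By \eqref{heq}, $Dg+\gamma pg=Du$. At the wall $v_t=0$, so $g=u_x/(sv_0)$ there. Hence
\[
\frac d{dt}\|g\|^2+c\|g\|^2\le C\big(\|Du\|^2+u_x(0,t)^2\big),
\]
and $\|g\|\le C$. The solution is thus bounded in $H^1$, and so is global. As in Proposition \ref{unif}, it is uniformly continuous.

\subsection{Convergence}
The function $\|\psi\|_\infty^4\le4\|\psi\|^2\|\psi_x\|^2$ is integrable and uniformly continuous in $t$. So $\|\psi\|_\infty\to0$. In the same way, \eqref{inenergy} and $\hat u'>0$ show that $v\to\hat v$ uniformly on bounded intervals.

Finally, let $x_j,t_j\to\infty$, and let $v^\infty$ be a locally uniform limit of the translates $v(x_j+x,t_j+t)$. The translates of $u$ tend to $u_+$, and by \eqref{inenergy} those of $u_x$ tend to zero in $L^2_{\rm loc}$. The momentum equation gives $p(v^\infty)_x=0$. Since $v^\infty(\cdot,t)-v_+\in L^2(\mathbb R)$, it follows that $v^\infty\equiv v_+$. Hence $\|v-\hat v\|_\infty\to0$, which proves Theorem \ref{inthm}. \qed

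\begin{thebibliography}{BDGJL}

\bibitem[BDGJL]{BDGJL} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, and C. Landim, \emph{Action functional and quasi-potential for the Burgers equation in a bounded interval}, Comm. Pure Appl. Math. 64 (2011).

\bibitem[BP]{BP} L. Bertini and M. Ponsiglione, \emph{A variational approach to the stationary solutions of Burgers equation}, arXiv:1008.0550.

\bibitem[BD]{BD} D. Bresch and B. Desjardins, \emph{Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model}, Comm. Math. Phys. 238 (2003).

\bibitem[CHNZ]{CHNZ} N. Costanzino, J. Humpherys, T. Nguyen, and K. Zumbrun, \emph{Spectral stability of noncharacteristic isentropic Navier--Stokes boundary layers}, Arch. Ration. Mech. Anal. 192 (2009); arXiv:0706.3415.

\bibitem[DLS]{DLS} B. Derrida, J. L. Lebowitz, and E. R. Speer, \emph{Free energy functional for nonequilibrium systems: an exactly solvable case}, Phys. Rev. Lett. 87 (2001).

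\bibitem[FLWZ]{FLWZ} L. Fan, H. Liu, T. Wang, and H. Zhao, \emph{Inflow problem for the one-dimensional compressible Navier--Stokes equations under large initial perturbation}, J. Differential Equations 257 (2014).

\bibitem[GMWZ]{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams, and K. Zumbrun, \emph{Existence and stability of noncharacteristic boundary layers for the compressible Navier--Stokes and viscous MHD equations}, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem[HH]{HH} L. He and F. Huang, \emph{Nonlinear stability of large amplitude viscous shock wave for general viscous gas}, J. Differential Equations 269 (2020).

\bibitem[Ho]{Ho} D. Hoff, \emph{Global solutions of the equations of one-dimensional, compressible flow with large data and forces, and with differing end states}, Z. Angew. Math. Phys. 49 (1998).

\bibitem[HQ]{HQ} F. Huang and X. Qin, \emph{Stability of boundary layer and rarefaction wave to an outflow problem for compressible Navier--Stokes equations under large perturbation}, J. Differential Equations 246 (2009).

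\bibitem[J]{J} S. Jiang, \emph{Large-time behavior of solutions to the equations of a one-dimensional viscous polytropic ideal gas in unbounded domains}, Comm. Math. Phys. 200 (1999).

\bibitem[Ka]{Ka} Ya. I. Kanel', \emph{On a model system of equations of one-dimensional gas motion}, Differ. Uravn. 4 (1968).

\bibitem[KOW]{KOW} M.-J. Kang, H. Oh, and Y. Wang, \emph{Asymptotic behavior toward viscous shock for the outflow problem of barotropic Navier--Stokes equations}, arXiv:2505.08171.

\bibitem[KV]{KV} M.-J. Kang and A. Vasseur, \emph{Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system}, J. Eur. Math. Soc. 23 (2021).

\bibitem[KVW]{KVW} M.-J. Kang, A. Vasseur, and Y. Wang, \emph{Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier--Stokes equations}, Adv. Math. 419 (2023).

\bibitem[KNZ]{KNZ} S. Kawashima, S. Nishibata, and P. Zhu, \emph{Asymptotic stability of the stationary solution to the compressible Navier--Stokes equations in the half space}, Comm. Math. Phys. 240 (2003).

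\bibitem[KS]{KS} A. V. Kazhikhov and V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977).

\bibitem[M]{M} A. Matsumura, \emph{Inflow and outflow problems in the half space for a one-dimensional isentropic model system of compressible viscous gas}, Methods Appl. Anal. 8 (2001).

\bibitem[MN]{MN} A. Matsumura and K. Nishihara, \emph{Large-time behaviors of solutions to an inflow problem in the half space for a one-dimensional system of compressible viscous gas}, Comm. Math. Phys. 222 (2001).

\bibitem[NZ]{NZ} T. Nguyen and K. Zumbrun, \emph{Long-time stability of large-amplitude noncharacteristic boundary layers for hyperbolic--parabolic systems}, J. Math. Pures Appl. 92 (2009).

\bibitem[SZ]{SZ} D. Serre and K. Zumbrun, \emph{Boundary layer stability in real vanishing viscosity limit}, Comm. Math. Phys. 221 (2001).

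\bibitem[ZZ]{ZZ} L. Zhang and H. Zhao, \emph{Stability of viscous shock waves of the compressible Navier--Stokes system with large initial perturbations}, arXiv:2611.29329.

\end{thebibliography}
\end{document}
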